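# Soliton resolution at finite-time blow-up for the fully parabolic Keller-Segel system in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-time blow-up for the parabolic-parabolic Keller-Segel system is described on flat tori, on rectangles, and on smooth bounded planar domains as long as no blow-up occurs on the boundary. Up to an error that vanishes in $L^1$, the cell density is the sum of a fixed function and finitely many concentrating copies of the stationary state $8(1+|x|^2)^{-2}$. The decomposition holds continuously in time, not only along a sequence. It requires no symmetry, no restriction on the mass and no lower bound for the free energy.

## 1. Introduction

The Keller-Segel model [12] describes cells of density $u$ which move up the gradient of a chemical $v$ that they produce. Its standard form is
$$\partial_tu=\nabla\cdot(\nabla u-u\nabla v),\qquad \tau\partial_tv=\Delta v-v+u\qquad\text{in }\Omega\times(0,T),\tag{1.1}$$
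with $\tau>0$. A constant chemotactic sensitivity can be scaled out. In this paper $\Omega$ is either a smooth bounded domain in $\mathbb R^2$, with homogeneous Neumann conditions for $u$ and $v$, or a flat two-dimensional torus.

Solutions of (1.1) can blow up in finite time. In the radial examples of Herrero and Velázquez [10] and Schweyer [18], the density concentrates like a *bubble*
$$U_{\varepsilon,\xi}(x)=\frac{8\varepsilon^2}{(\varepsilon^2+|x-\xi|^2)^2},\qquad\int_{\mathbb R^2}U_{\varepsilon,\xi}=8\pi,$$
with $\varepsilon=o(\sqrt{T-t})$. Zhigun [22] showed that generalised supersolutions exist beyond blow-up. Her formulation contains a measure about which little is known, and it leaves open what the singularity looks like.

More is known for the parabolic-elliptic system, $\tau=0$. There the blow-up set is finite and carries Dirac masses [19], these masses are quantised [20], and continuations with measure-valued terms exist [7, 13]. Radial blow-up has a universal profile (see [4]), while without symmetry two bubbles can collide [6]. The general results rest on the symmetry of the Green function and on second moment identities, which are lost when $\tau>0$.

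For (1.1) itself, Nagai, Senba and Suzuki [17] proved that a Dirac mass forms at each isolated blow-up point, and that blow-up points are isolated if the free energy is bounded below. Radial blow-up is of type II [14]. Lower bounds for the blow-up rate are given in [15] and by Heihoff and Winkler [9], who describe it as widely open to what extent the mechanism of [10] is typical.

We show that the concentration of bubbles is the only mechanism (Theorem 3.1). Statements of this kind are called soliton resolution. For the harmonic map flow, a bubble decomposition that is continuous in time was obtained in [11]. That argument uses finiteness of the total dissipation, which is not available for (1.1).

The proof has three main ingredients.

1. The dissipation controls the curvature of an $SU(2)$ connection. Estimating its holonomy yields a differential inequality which forces the mass of a disc towards $8\pi\mathbb Z$.
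2. A bubble that is too small compared with the surrounding density causes blow-up at once. This follows from a local virial inequality, in which the delay of the signal turns out to be a time derivative.
3. Consequently, wherever the mass fails to be quantised, the local dissipation grows more slowly than any power of the logarithm of the scale. This makes blow-up limits rigid.

Several ideas are borrowed. The connection is the zero-curvature representation of the Liouville equation used for Chern-Simons vortices [8]. Symmetrisation and weak scaling limits go back to [19, 20], and the virial test function appears for $\tau=0$ in [2]. The logarithmic estimate is Moser's [16]. Comparing the energy with its dissipation is the strategy of [21].

Section 2 fixes notation and collects standard tools, and Section 3 states the results. Section 4 contains estimates at a fixed time and Section 5 estimates for the evolution. The two theorems are proved in Sections 6 and 7.

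## 2. Preliminaries

**Notation 2.1.**

1. $(u,v)$ is a fixed classical solution with $u>0$, $v\ge0$, mass $M$ and maximal existence time $T<\infty$. After a shift of time it is smooth on $\overline\Omega\times[0,T)$.
2. Constants $C,c$ and those implied by $\lesssim$ may depend on this solution and on fixed parameters, but not on time or on the frames defined below. The exponent $\theta>0$ can be chosen arbitrarily small, at the cost of the constants. We write $B_r=B(0,r)$.
3. We set
$$p=\log u-v,\quad j=u\nabla p,\quad g=\Delta v+u,\quad \mathfrak d=u|\nabla p|^2+\tau v_t^2+v^2,\quad m(y,r)=m(y,r;t)=\int_{B(y,r)}u .$$
The integral of $\mathfrak d$ over a space-time set is the *dissipation* in that set.
4. In the *frame* with centre $x_0$ and radius $r$, we replace $(u,v)$ by $(r^2u,v)(x_0+rx,t_0+r^2t)$ and the term $v^2$ in $\mathfrak d$ by $r^4v^2$. Then $g=\tau v_t+r^2v$ and $g^2\lesssim\mathfrak d$. Masses and dissipation are unchanged. The discs used always lie in $\Omega$.
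5. In a frame, $\Theta(t)=1+\int_{B_4}\mathfrak d$ and $\lambda=\Theta^{-1/2}$. The frame is *calm* at time $t$ if $\Theta(t)\le2$.

### 2.1. Linear estimates

The Gaussian bounds for the heat kernel (see, e.g., [15]) give $\|v\|_{L^4(\Omega)}\lesssim1$ and
$$|\nabla v(x,t)|\lesssim1+\int_0^t\!\!\int_\Omega s^{-3/2}e^{-c|x-y|^2/s}u(y,t-s)\,dy\,ds.\tag{2.1}$$
Splitting the time integral at $s=r^2$, we obtain in every frame
$$\|\nabla v\|_{L^q(B(y,r))}\lesssim r^{2/q-1}\qquad(1\le q<2).\tag{2.2}$$

In a frame, let $\bar v$ be the mean of $v$ over $B_1$, let $W=-\frac1{2\pi}\log|\cdot|*(u1_{B_4})$, and let $Z=v-\bar v-W$. Then $\Delta Z=g$ in $B_4$, and $W,Z$ are bounded in $W^{1,q}(B_4)$ for $q<2$. By elliptic regularity and interpolation,
$$\|Z\|_{H^2(B_{7/2})}\lesssim\sqrt\Theta,\qquad\|\nabla Z\|_{L^2(B_3)}\lesssim\Theta^\theta.\tag{2.3}$$

Since $u_t=\nabla\cdot j$, every Lipschitz function $\phi$ supported in a disc $B$ satisfies
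$$\Big|\frac d{dt}\int u\phi\Big|+\Big|\frac d{dt}\Big(\int u\phi^2\Big)^{1/2}\Big|\lesssim\|\nabla\phi\|_\infty\Big(\int_B\mathfrak d\Big)^{1/2}.\tag{2.4}$$
So the mass that moves a distance $s$ during a time interval $I$ is at most $Cs^{-1}\int_I(\int_B\mathfrak d)^{1/2}dt$. We refer to this as *transport*.

In a parabolic cylinder of radius $r$ where $|\nabla v|\lesssim1/r$, the density obeys the scale-invariant local $L^1$–$L^\infty$ estimate, the Hölder estimate and the Harnack inequality [1].

**Lemma 2.2.** *There is $\eta_0>0$ with the following property. If $m(y,2r;t)\le\eta_0$ for $t\in[t_0-4r^2,t_0]$, then $r^2u+r|\nabla v|\lesssim1$ on $B(y,r/2)\times[t_0-r^2/4,t_0]$.*

*Proof.* Let $d=\min\{2r-|x-y|,\sqrt{t-t_0+4r^2}\}$. Suppose that the maximum of $d^2u$ exceeds $16$, and write $u=s^{-2}$ at a maximum point. Then $u\le4s^{-2}$ in the backward cylinder of radius $2s$ at that point. By (2.1), $|\nabla v|\lesssim1/s$ in the cylinder of radius $s$. The $L^1$–$L^\infty$ estimate gives $s^{-2}\le C\eta_0s^{-2}$, which is false for small $\eta_0$. Hence $d^2u\le16$, and (2.1) bounds $\nabla v$. ∎

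### 2.2. The local energy

In a frame of radius $r$, take $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1$, and set
$$E_\varphi=\int\varphi\Big(u\log u-u(v-\bar v)+\tfrac12|\nabla v|^2\Big).$$
Then
$$E_\varphi'=-\int\varphi\,(u|\nabla p|^2+gv_t)-\int(p+\bar v+1)\,j\cdot\nabla\varphi-\int v_t\nabla v\cdot\nabla\varphi+\bar v'\int\varphi u .$$
With $\Gamma^2=1+\int_{\operatorname{supp}\nabla\varphi}(u(p+\bar v)^2+|\nabla v|^2)$, it follows that
$$c\int_{t_-}^{t_+}\!\!\int\varphi\,\mathfrak d\le E_\varphi(t_-)-E_\varphi(t_+)+C\int_{t_-}^{t_+}\Big(r^2+\Gamma\Big(\int_{B_1}\mathfrak d\Big)^{1/2}\Big)dt.\tag{2.5}$$
Inserting $v-\bar v=W+Z$ and integrating by parts gives
$$E_\varphi=\int\varphi u\big(\log u-\tfrac12W\big)+\tfrac12\int\varphi|\nabla Z|^2+\tfrac14\int W^2\Delta\varphi-\int Z\,\nabla W\cdot\nabla\varphi.\tag{2.6}$$
The last two terms are bounded.

### 2.3. The Liouville equation

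Let $\Delta_0$ be the Laplacian of the round metric $U_{1,0}|dx|^2$ on $S^2=\mathbb R^2\cup\{\infty\}$. By [5], the bounded solutions of $-\Delta_0\omega=e^\omega-1$ are the functions $\log(U_{\varepsilon,\xi}/U_{1,0})$. They form a three-dimensional manifold. Its tangent space is the kernel of the linearised operator, because this operator is conformally equivalent to $\Delta_0+1$, whose kernel consists of the first spherical harmonics.

Compactness and inversion of the linearised operator give the following. If $\|\omega\|_\infty\lesssim1$ and $-\Delta_0\omega=e^\omega-1+h$ with $h$ small in $L^2(S^2)$, then
$$\|\omega-\log(U_{\varepsilon,\xi}/U_{1,0})\|_\infty\lesssim\|h\|_{L^2(S^2)}\quad\text{for some }\varepsilon\asymp1,\ |\xi|\lesssim1.\tag{2.7}$$

## 3. Main results

The blow-up set $S\subset\overline\Omega$ consists of the points in every neighbourhood of which $u$ is unbounded. We assume that
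$$S\cap\partial\Omega=\emptyset.\tag{3.1}$$
On a torus this is no restriction.

**Theorem 3.1 (Soliton resolution).** *The set $S$ is finite. There are a function $u_*\in L^1(\Omega)\cap C(\overline\Omega\setminus S)$, integers $k_z\ge1$ for $z\in S$, and parameters $\varepsilon_{z,i}(t)>0$, $\xi_{z,i}(t)\in\Omega$, $1\le i\le k_z$, such that*
$$\lim_{t\uparrow T}\Big\|u(t)-u_*-\sum_{z\in S}\sum_{i=1}^{k_z}U_{\varepsilon_{z,i}(t),\,\xi_{z,i}(t)}\Big\|_{L^1(\Omega)}=0.$$
*Moreover, as $t\uparrow T$,*
$$\xi_{z,i}\to z,\qquad\frac{\varepsilon_{z,i}}{\sqrt{T-t}}\to0,\qquad\frac{|\xi_{z,i}-\xi_{z,l}|}{\varepsilon_{z,i}+\varepsilon_{z,l}}\to\infty\quad(i\ne l).$$

In particular, the mass collapsing at $z$ is $8\pi k_z$, and $(T-t)\sup_{B(z,\delta)}u(t)\to\infty$ for every $\delta>0$. The theorem rests on a classification of all blow-up limits.

**Theorem 3.2 (Blow-up limits).** *Let $x_n\in\Omega$, $t_n\uparrow T$ and $\rho_n\to0$. Suppose that $\rho_n^2u(x_n+\rho_n\,\cdot\,,t_n)$ converges vaguely to a measure $\nu$ on $\mathbb R^2$. Then one of the following holds.*

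*(i) $\nu$ is a finite, possibly empty, sum of Dirac masses with weights in $8\pi\mathbb N$.*

*(ii) $\nu$ is a bubble, the convergence is locally uniform, and $\rho_n^2=o(T-t_n)$.*

**Remark 3.3 (Scope).** A solution of the Neumann problem on a rectangle extends by even reflection to a torus. Rectangles are therefore covered without (3.1), with collapse masses in $4\pi\mathbb N$ on the sides and in $2\pi\mathbb N$ at the corners. Blow-up on a curved boundary is not covered. We also do not decide whether $k_z\ge2$ occurs.

## 4. Estimates at a fixed time

### 4.1. The mass of a disc

**Lemma 4.1.** *For every disc,*
$$\operatorname{dist}\big(m(y,r),8\pi\mathbb Z\big)\lesssim r\,\partial_rm(y,r)+r\Big(\int_{B(y,r)}\mathfrak d\Big)^{1/2}.$$

*Proof.* With the quaternion units $\mathbf i,\mathbf j,\mathbf k$, set
$$\mathcal A_1=\sqrt{u/8}\;\mathbf i-\tfrac14\partial_2v\,\mathbf k,\qquad\mathcal A_2=\sqrt{u/8}\;\mathbf j+\tfrac14\partial_1v\,\mathbf k.$$
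The curvature of this connection is
$$\mathcal F=\partial_1\mathcal A_2-\partial_2\mathcal A_1+[\mathcal A_1,\mathcal A_2]=\sqrt{u/32}\,(\partial_1p\,\mathbf j-\partial_2p\,\mathbf i)+\tfrac14g\,\mathbf k,$$
so $|\mathcal F|^2\lesssim\mathfrak d$.

Use polar coordinates $(r,\vartheta)$ about $y$. Let the unit quaternion $\mathcal P$ solve $\partial_\vartheta\mathcal P=\mathcal P\mathcal A_\vartheta$ with $\mathcal P(r,0)=1$, and let $H(r)=\mathcal P(r,2\pi)$. Differentiation gives
$$\partial_\vartheta\big((\partial_r\mathcal P-\mathcal P\mathcal A_r)\mathcal P^{-1}\big)=r\,\mathcal P\mathcal F\mathcal P^{-1}.$$
Hence $|H'-[H,\mathcal A_r(r,0)]|\le\oint|\mathcal F|\,ds$. The commutator is orthogonal to $H-1$, and therefore $|H(r)-1|\le\int_{B(y,r)}|\mathcal F|$.

The $\mathbf k$-component of $\mathcal A_\vartheta$ is $\frac r4\partial_rv$. Let $\omega(\vartheta)$ be its primitive with $\omega(0)=0$. Then $\omega(2\pi)=\frac14\int_{B(y,r)}g-\frac m4$.

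Write $\mathcal P=\widetilde{\mathcal P}e^{\omega\mathbf k}$. Then $\partial_\vartheta\widetilde{\mathcal P}=\widetilde{\mathcal P}\mathcal B$, where $\mathcal B\in\operatorname{span}(\mathbf i,\mathbf j)$ and $|\mathcal B|=r\sqrt{u/8}$. Iterating the integral equation once shows that the component of $\widetilde{\mathcal P}(2\pi)$ in $\operatorname{span}(1,\mathbf k)$ differs from $1$ by at most
$$\Big(\int_0^{2\pi}|\mathcal B|\Big)^2\le\tfrac\pi4\,r\,\partial_rm .$$
The projection onto this span commutes with right multiplication by $e^{\omega\mathbf k}$. Thus $|e^{\omega(2\pi)\mathbf k}-1|\le|H-1|+\frac\pi4r\partial_rm$, and the claim follows. ∎

For the rest of this section we work in a frame, with $y\in B_3$.

**Lemma 4.2.** *There is $\alpha\in(0,\frac12]$ with the following property. If $k\in\mathbb N_0$, $0\le r_1<r_2\le\lambda$ and $|m(y,r)-8\pi k|\le7\pi$ on $[r_1,r_2]$, then on this interval*
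$$-C(r_1/r)^\alpha-Cr/\lambda\le m(y,r)-8\pi k\le C(r/r_2)^\alpha .$$

*Proof.* By Lemma 4.1, $e=m-8\pi k$ satisfies $\alpha|e|\le re'+Cr/\lambda$ for a small $\alpha$. Integrate $(r^\alpha e)'\ge-Cr^\alpha/\lambda$ from $r_1$ to $r$, and $(r^{-\alpha}e)'\ge-Cr^{-\alpha}/\lambda$ from $r$ to $r_2$. ∎

### 4.2. The concentration radius and the energy

Define $a(y)=\inf\{r:m(y,r)\ge4\pi\}$. For $\rho\le\lambda/4$, the function $a_\rho=\min\{a,\rho\}$ is $1$-Lipschitz. Lemma 4.2 gives
$$\begin{aligned}m(y,r)&\lesssim(r/a_\rho(y))^\alpha&&\text{for }r\le a_\rho(y),\\ m(y,r)&\ge8\pi-C(a(y)/r)^\alpha-Cr/\lambda&&\text{for }a(y)\le r\le\lambda,\\ m(y,r)&\le8\pi+C(r/\rho)^\alpha&&\text{for }r\le\rho,\ \text{if }m(y,\rho)\le12\pi.\end{aligned}\tag{4.1}$$
Since $W(y)=\frac1{2\pi}\int_0^1m(y,r)\frac{dr}r+O(1)$, we obtain
$$W(y)\ge4\log\frac1{a_\rho(y)}-C\log\frac1\rho,\quad\text{and}\quad W(y)\le4\log\frac1{a_\rho(y)}+C\log\frac1\rho\ \text{ if }m(y,\rho)\le12\pi.\tag{4.2}$$

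Apply the same formula for $W$, together with (2.3), in the calm frame with centre $y$ and radius $\lambda/4$. It shows that $v$ has bounded oscillation on $B=B(y,a_\rho(y)/4)$. Now $|\nabla(\sqrt u\,e^{-v/2})|^2\le e^{-v}\mathfrak d$, so the Sobolev inequality gives $a_\rho(y)^2\int_Bu^2\lesssim(\int_Bu+\lambda^2\int_B\mathfrak d)^2$. Summing over a cover by such discs with bounded overlap yields
$$\int_{B_3}u^2a_\rho^2\lesssim1.\tag{4.3}$$

**Lemma 4.3.** *For each $\eta>0$ there is $c>0$ with the following property. If $L\ge2+\log\Theta$, $\rho\le c(\Theta L)^{-1/2}$ and $a\ge e^{-L}$ on $B(y,\rho)\subset B_3$, then $m(y,c\rho)\le8\pi+\eta$.*

*Proof.* For a large integer $N$, choose $r\in[N^{-N}\rho,\rho/N]$ with $m(y,Nr)-m(y,r)\le M/N$. Let $X=(x-y)\zeta$, where $\zeta$ is a cut-off between the radii $r$ and $2r$. We have
$$-\int X\cdot j=\int u\,\nabla\cdot X-\frac1{4\pi}\iint_{B_4\times B_4}\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}u(x)u(x')+\int uX\cdot\nabla Z .$$
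With $m=m(y,r)$, the first two terms on the right equal $2m-m^2/4\pi+O(1/N)$. The left side is $O(r\sqrt\Theta)$.

By (4.3), $\|u\|_{L^2(B(y,\rho))}\lesssim e^L$. Interpolation with the mass bounds $u$ in $L^{L/(L-1)}(B(y,\rho))$. By (2.3), $\|\nabla Z\|_{L^L(B_3)}\lesssim\sqrt{L\Theta}$. So the last term is $O(r\sqrt{L\Theta})$. Take $N$ large and then $c$ small. ∎

**Lemma 4.4.** *We always have $E_\varphi\lesssim\Theta^\theta$. If $L\ge2+\log\Theta$ and $a\ge e^{-L}$ on $B_2$, then $E_\varphi\ge-C\log(\Theta L)$.*

*Proof.* For the upper bound, take $\rho=\lambda/4$ and use (2.3), (2.6), (4.2) and (4.3), together with $\log(ua_\rho^2)\le ua_\rho^2$.

For the lower bound, take $\rho=c(\Theta L)^{-1/2}$. By Lemma 4.3, the second part of (4.2) holds on $B_1$. By (2.6) and Jensen's inequality,
$$E_\varphi\ge\int\varphi u\log(ua_\rho^2)-C\log\frac1\rho\ge-C\log\int_{B_1}a_\rho^{-2}-C\log\frac1\rho .$$
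Vitali's covering lemma gives $|\{a<s\}\cap B_1|\lesssim s^2$, so $\int_{B_1}a_\rho^{-2}\lesssim\rho^{-2}+L$. ∎

### 4.3. A single bubble

**Lemma 4.5.** *There is $\kappa\in(0,\frac12)$ with the following property. In a calm frame, let $m(0,\delta)\ge7\pi$ and $m(0,4)\le10\pi$, with $\delta$ small. Then there are $\varepsilon,\xi$ with $\varepsilon+|\xi|\lesssim\delta$ such that, on $B(\xi,\frac14)$ and with $b=\varepsilon^2+|x-\xi|^2$,*
$$v=\mathrm{const}-2\log b+O(b^\kappa),\qquad\sqrt u=(1+O(b^\kappa))\sqrt{U_{\varepsilon,\xi}}+f.\tag{4.4}$$
*For every $q<\infty$ and $\varepsilon\le s\le\frac14$, the remainder satisfies $\|f\|_{L^q(B(\xi,s))}\lesssim s^{2/q}(\int_{B_4}\mathfrak d)^{1/2}$.*

*Proof. Step 1: bounds.* Let $\xi_0$ minimise $a$ on $\overline{B_2}$, and let $\varepsilon_0=a(\xi_0)\le\delta$. The disc $B(\xi_0,\varepsilon_0)$ meets $B_\delta$, since $4\pi+7\pi>10\pi$.

By (4.1), a point with small $a(y)$ carries mass $7\pi$ within distance $Ca(y)$, and there is no room for two disjoint discs of this kind. Hence $a_{\lambda/4}(y)\asymp\varepsilon_0+|y-\xi_0|$ on $B_1$. By (2.3) and (4.2), $e^{v-\bar v}\asymp(\varepsilon_0+|x-\xi_0|)^{-4}$.

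Let $\psi=\sqrt u\,e^{-(v-\bar v)/2}$, let $\psi_0$ be its mean over $B(\xi_0,\varepsilon_0)$, and let $f=(\psi-\psi_0)e^{(v-\bar v)/2}$. On the dyadic annulus of radius $s$ about $\xi_0$ we have $\int|\nabla\psi|^2\lesssim s^4\int\mathfrak d$. Chaining the Sobolev-Poincaré inequalities on these annuli gives the bound for $f$. Since $m(\xi_0,\varepsilon_0)=4\pi$, we have $\psi_0\asymp\varepsilon_0$. So the $L^2$-average of $u$ on the annulus of radius $s$ is at most $C(\varepsilon_0^2s^{-4}+1)$.

*Step 2: the profile.* Let $\Lambda=\varepsilon_0^{-1/4}$, and let $w$ be the Newtonian potential of $u1_{B(\xi_0,\Lambda\varepsilon_0)}$. By (4.1), this function has mass $m=8\pi+O(\Lambda^{-\alpha})$. Estimating the potential of the remaining mass annulus by annulus, and using (2.3), we get
$$v-w=\mathrm{const}+O\big(\Lambda^{-1}+|x-\xi_0|^{1/2}\big)\quad\text{on }B(\xi_0,\tfrac13).\tag{4.5}$$

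Rescale so that $\xi_0=0$ and $\varepsilon_0=1$. By Step 1, $\omega=w+\frac m{4\pi}\log(1+|x|^2)+\mathrm{const}$ is bounded on $S^2$. By (4.5), the constant can be chosen so that, on $B_\Lambda$,
$$\sqrt u=(1+O(\Lambda^{-\alpha/2}))\,e^{\omega/2}\sqrt{U_{1,0}}+f .$$
The $L^q$-averages of $f$ are now $O(\Lambda^{-4})$, and the complement of $B_\Lambda$ has spherical area $O(\Lambda^{-2})$. Hence $-\Delta_0\omega=e^\omega-1+h$ with $\|h\|_{L^2(S^2)}\lesssim\Lambda^{-\alpha/2}$.

Now (2.7) determines $\omega$, and with it $w$ and $\psi_0$. Together with (4.5), this gives (4.4). ∎

## 5. Estimates for the evolution

### 5.1. A very small bubble causes blow-up

**Proposition 5.1.** *There is $C_0$ with the following property. In a frame, let $P\ge2$ and $e^{-P}\le\mu\le1$, and set $\Theta^*=\Theta+\|\log(1+\mu/u)\|_{H^1(B_4)}^2$. Suppose that the solution exists on $[t_1,t_1+1/P]$ and that*
$$\int_{t_1}^{t_1+s}\Theta^*\,dt\le Ps\qquad\text{for }0<s\le1/P .$$
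*Then $a\ge e^{-C_0P}$ on $B_2$ at time $t_1$.*

*Proof.* Suppose that $a(y)=e^{-L}$ at time $t_1$, with $L\ge C_0P$ and $C_0$ large.

*Step 1: parameters.* If a point within distance $L^{-2}$ of $y$ has $a<e^{-2L}$, replace $y$ by this point and update $L$. The process stops, and it moves $y$ by $O(L^{-2})$. Take the final point as the origin. Lemma 4.3 gives $m(0,cL^{-2};t_1)\le9\pi$. Set
$$R=e^{-\alpha L/6},\qquad\ell=\log(1/R),\qquad I=[t_1,t_1+\ell R^2],\qquad\gamma=\kappa/4 .$$
We write $A\lessapprox B$ for $A\lesssim\ell^CB$. Thus $P\lessapprox1$ and $\int_I\Theta^*\lessapprox R^2$. By (4.1),
$$m(0,Ce^{-L};t_1)\ge7\pi,\qquad|m(0,R^{3/\alpha};t_1)-8\pi|\lessapprox R^3.\tag{5.1}$$
By transport, $m(0,R^{3/2})\ge7\pi$ and $m(0,cL^{-2}/2)\le10\pi$ throughout $I$.

Call $t\in I$ *tame* if $\Theta(t)\le R^{-\gamma/4}$. At tame times, Lemma 4.5 applies in the frame with centre $0$ and radius $R^{\gamma/4}$. It provides $\varepsilon$, $\xi$, $b$ and $U=U_{\varepsilon,\xi}$. In the present units, the errors $O(b^\kappa)$ are $O(R^\kappa)$ on $B_{5R}$, and the $L^q$-averages of $f$ are $O(\sqrt\Theta)$.

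Let $\zeta$ be a radial cut-off between $3R$ and $4R$. The time $t_1$ is tame, with $\varepsilon+|\xi|\lesssim e^{-L}$. Therefore
$$\int u\zeta^2|x|^2\lessapprox R^4\tag{5.2}$$
at $t_1$, and by (2.4) on all of $I$. Hence $\varepsilon+|\xi|\lessapprox R^2$ at tame times. With $1/q=1-\kappa/8$, (4.4) then gives
$$\|(u-U)\sqrt b\,\|_{L^1(B_{5R})}+\|(u-U)\sqrt b\,\|_{L^q(B_{5R})}\lesssim R^{2+\gamma}.\tag{5.3}$$

We also need parameters that are differentiable on all of $I$:
$$\hat\xi=\frac{\int u\zeta x}{\int u\zeta},\qquad\hat\varepsilon=R^{2+\gamma}+\frac1{4\pi^2}\int u\zeta\,|x-\hat\xi| .$$
By (5.2) and (2.4), $\hat\varepsilon+|\hat\xi|\lessapprox R^2$ and $|\hat\varepsilon'|+|\hat\xi'|\lesssim\sqrt\Theta$. Since $\int U|x-\xi|=4\pi^2\varepsilon$, (5.3) gives
$$|\hat\varepsilon-\varepsilon|+|\hat\xi-\xi|\lesssim R^{2+\gamma}\quad\text{at tame times}.\tag{5.4}$$

*Step 2: the virial inequality.* Let $\chi(x)=(1-|x|^2/R^2)_+^2$ and $Y=\int u\chi(x-\hat\xi)-8\pi$. By (5.2), $|Y'|\lessapprox\sqrt\Theta$. By (5.1), (4.4) and (5.4), $-R^{2+\gamma}\lessapprox Y(t_1)\lessapprox R^2$. So $|Y|\lessapprox R^2$ on $I$.

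Fix a tame time. Write $X=x-\xi$, $s=|X|^2/R^2$ and $\chi=\chi(X)$. Replacing $\hat\xi$ by $\xi$ changes $R^{-2}Y$ and $Y'=-\int(j+u\hat\xi')\cdot\nabla\chi(x-\hat\xi)$ by $O(R^{\gamma/2})$. Also $\int u\nabla\chi=\int(u-U)\nabla\chi=O(R^\gamma)$. Hence
$$Y'=\int u(\Delta\chi+\nabla v\cdot\nabla\chi)+O(R^{\gamma/2}).$$

Split $v=v_1+v_2$, where $v_1$ is the Newtonian potential of $u1_{B(\xi,2R)}$, and let $m=m(\xi,2R)$. Symmetrisation gives $\int u\nabla v_1\cdot\nabla\chi=-\frac1{4\pi}\iint\mathcal K\,u\,u$ over $B(\xi,2R)^2$, where
$$\mathcal K(X,X')=\frac{(\nabla\chi(X)-\nabla\chi(X'))\cdot(X-X')}{|X-X'|^2},\qquad\mathcal K(X,0)=-\frac{4(1-s)_+}{R^2}.$$
With $\mathcal K(0,0)=-4R^{-2}$, we have
$$|\mathcal K(X,X')-\mathcal K(X,0)-\mathcal K(0,X')+\mathcal K(0,0)|\lesssim R^{-4}|X||X'|.$$
By (5.3), $\int_{B(\xi,2R)}u|X|\lesssim\varepsilon+R^{2+\gamma}$. Put $A=\int u(1-s)_+$. Since $\Delta\chi=8R^{-2}(2s-1)1_{\{s<1\}}$, we find
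$$\int u(\Delta\chi+\nabla v_1\cdot\nabla\chi)=\frac8{R^2}\int_{\{s<1\}}u+\frac{2(m-8\pi)A-m^2}{\pi R^2}+O\Big(\frac{\varepsilon^2}{R^4}+R^{2\gamma}\Big).$$

Here $2(m-8\pi)A-m^2\ge-64\pi^2-(m-A)^2$, and $m-A\lessapprox R^2$ by (5.2). Moreover $1-\chi\ge s$ on $\{s<1\}$. Set $G=R^{-4}\int_{\{s<1\}}u|X|^2$. Applying (4.4) on $\{|X|<R^{3/2}\}$ shows $G\ge c\ell\varepsilon^2R^{-4}-R$. Since $\ell$ is large, $G$ absorbs the error $\varepsilon^2R^{-4}$, and we obtain
$$Y'\ge8R^{-2}Y+G+\int u\nabla v_2\cdot\nabla\chi-CR^{\gamma/2}.\tag{5.5}$$

*Step 3: the delay term.* By (2.3) and the mass bounds on annuli that follow from (4.4), $\|\nabla v_2\|_{L^{q'}(B(\xi,R))}\lesssim R^{-\gamma/4}$. So (5.3) allows us to replace $u$ by $U$ in the integral in (5.5).

Let $\omega=4\varepsilon^2/b$, so that $UX=-\nabla\omega$. Then $U\nabla\chi$ is the gradient of a radial function supported in $\overline{B(\xi,R)}$, which differs from $4R^{-2}\omega\,\zeta(X)$ by $\lessapprox R$ in $L^2$. On this disc $\Delta v_2=g$.

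Let $\hat b$, $\hat\omega$ and $\hat\zeta=\zeta(x-\hat\xi)$ be formed with the parameters $\hat\varepsilon,\hat\xi$. By (5.4), $\|\omega\zeta(X)-\hat\omega\hat\zeta\|_2\lesssim R^{2+\gamma}$. The term $g-\tau v_t$ is bounded in $L^4$, and $\|\hat\omega\|_{4/3}\lessapprox R^3$. Therefore
$$\int u\nabla v_2\cdot\nabla\chi=-\frac{4\tau}{R^2}\int v_t\,\hat\omega\hat\zeta+O(R^{\gamma/2}).\tag{5.6}$$

On all of $I$, let $\tilde v$ be $v+2\log\hat b$ minus its mean over $B_R$, and set $Q=\int\tilde v\,\hat\omega\hat\zeta$. The derivative of that mean is $O(\sqrt\Theta/R)$, and $|\partial_t(\hat\omega\hat\zeta)|\lesssim\sqrt\Theta\,\hat\varepsilon/\hat b$. In $\int\partial_t(\log\hat b)\,\hat\omega\hat\zeta$, the term containing $\hat\xi'$ is odd and vanishes. Thus
$$Q'=\int v_t\,\hat\omega\hat\zeta+8\pi(\hat\varepsilon^2)'+O\big(\sqrt\Theta\,(\mathcal E+R^{5/2})\big),\qquad\mathcal E=\hat\varepsilon\int_{B_{5R}}\frac{|\tilde v|}{\hat b}.$$
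Also $|Q|\lesssim\hat\varepsilon\,\mathcal E$.

By (2.2) and the Poincaré inequality, the averages of $|\tilde v|$ over $B(\hat\xi,r)$ are $O(\ell)$ for $\hat\varepsilon\le r\le6R$. So $\mathcal E\lessapprox R^2$ at all times. At tame times, $\tilde v=2\log(\hat b/b)+O(R^\kappa)$ by (4.4), and (5.4) gives $\mathcal E\lessapprox R^{2+\gamma}$.

Define $\widetilde Y=Y+4\tau R^{-2}(Q-8\pi\hat\varepsilon^2)$. Then $|\widetilde Y|\lessapprox R^2$ and $|\widetilde Y'|\lessapprox\sqrt\Theta$ on $I$, and $-\widetilde Y(t_1)\lessapprox R^{2+\gamma}$. By (5.5) and (5.6),
$$\widetilde Y'\ge8R^{-2}\widetilde Y+G-CR^{\gamma/2}\quad\text{at tame times}.\tag{5.7}$$

*Step 4: conclusion.* On at least half of $[t_1,t_1+R^2]$ we have $\Theta^*\le2P$, and these times are tame. The mean of an $H^1$ function over a disc of radius $R$ is at most $C\sqrt\ell$ times its norm. So at these times $u\ge\mu e^{-C\sqrt{P\ell}}$ on half of $B(\xi,R)$. Since $P\lesssim\ell/C_0$, this gives $G\ge R^{\gamma/16}$ if $C_0$ is large.

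At times that are not tame, $\sqrt\Theta\le R^{\gamma/8}\Theta$. The integral of $|\widetilde Y'|+R^{-2}|\widetilde Y|$ over these times is therefore $\lessapprox R^{2+\gamma/8}$.

Multiply (5.7) by $e^{-8(t-t_1)/R^2}$ and integrate over $I$. This gives $R^8\,\widetilde Y(t_1+\ell R^2)\ge cR^{2+\gamma/16}$, which contradicts $|\widetilde Y|\lessapprox R^2$. ∎

### 5.2. Propagation of positivity

**Lemma 5.2.** *In a frame, let $0<\sigma\le t_1\le1$, and let $J\ge1$ bound the dissipation in $B_8\times[0,t_1]$. Suppose that $|\{u\ge\mu\}\cap B_1|\ge1$ for all $t\in[0,\sigma]$. Then $\beta=\log(1+\mu/u)$ satisfies*
$$\sup_{[\sigma,t_1]}\|\beta\|_{L^1(B_4)}+\int_\sigma^{t_1}\|\beta\|_{H^1(B_4)}^2\,dt\lesssim(J/\sigma)^2 .$$

*Proof.* Let $\zeta=(64-|x|^2)_+$, $G=\int\zeta^2\beta$, $\bar\beta=G/\int\zeta^2$ and $X=\|\zeta\nabla\beta\|_2$. The weighted Poincaré inequality $\|\beta-\bar\beta\|_{L^2(B_8)}\lesssim X$ from [3] gives $\|\zeta(\beta-\bar\beta)\|_{H^1}\lesssim X$.

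As a function of $u$, $\beta$ satisfies $\beta''\ge\beta'^2$. Also $h=\beta-u\beta'$ lies in $[\beta,\beta+1]$. Integration by parts gives
$$G'=-\int\zeta^2\beta''|\nabla u|^2-\int\nabla\beta\cdot\nabla\zeta^2+\int\zeta^2h\,\Delta v+\int\beta\,\nabla v\cdot\nabla\zeta^2 .$$
Use $h\Delta v\le hg$, and split off $\bar\beta$ in the last two integrals. The part containing $\bar\beta$ is $\bar\beta\int\zeta^2u\lesssim G$. By (2.2), the rest is at most $C(1+X)(1+\|g\|_{L^2(B_8)})$. Hence
$$G'\le-\tfrac12X^2+C\Big(1+\int_{B_8}\mathfrak d\Big)+CG.\tag{5.8}$$

On $[0,\sigma]$ the hypothesis gives $G\lesssim1+X$, so $G'\le-cG^2+C(1+\int_{B_8}\mathfrak d)$. Integrating the resulting inequality for $1/G$ shows that $\min_{[0,\sigma]}G\lesssim J/\sigma$. From the time of this minimum on, apply Gronwall's lemma to (5.8). ∎

**Definition 5.3.** Fix $\eta>0$. A triple $(x_0,t_0,\rho)$ is a *seed* if $\operatorname{dist}(m(x_0,r;t_0),8\pi\mathbb Z)\ge\eta$ for all $r\in[\rho,2\rho]$. For $r\ge\rho$ we write $K=1+\log(r/\rho)$. From now on, constants may depend on $\eta$.

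**Lemma 5.4.** *Let $(x_0,t_0,\rho)$ be a seed, $r\ge\rho$, $0<\sigma<1$, $t_0<t_1\le t_0+r^2$ and $t_1<T$. Let $J\ge2$ bound the dissipation in $B(x_0,40r)\times[t_0,t_1]$. Then there is $P\lesssim(J/\sigma)^CK$ such that, in the frame with centre $x_0$ and radius $r$,*
$$\Theta\le P\qquad\text{and}\qquad a\ge e^{-P}\ \text{ on }B_2$$
*at all times of $[t_0,t_1]$ outside a set of measure $\sigma r^2$.*

*Proof.* We may assume $t_1-t_0>\sigma r^2$. We first work in the frame of radius $\rho$, with $t_0=0$. Let $\delta=c\sigma/J$, and choose $t'\in[\delta,2\delta]$ with $\Theta(t')\lesssim J/\delta$. By transport, $\operatorname{dist}(m(0,r';t'),8\pi\mathbb Z)\ge\eta/2$ for $1.2\le r'\le1.8$. Let $s=c\delta/J$, so that $s\sqrt{\Theta(t')}$ is small.

We claim that at time $t'$ some $y\in B_2$ satisfies $m(y,2s)\le\eta_0/2$ and $m(y,s)\ge c's^2$, for a small constant $c'$. Suppose not. The points with $m(y,2s)>\eta_0/2$ lie in a bounded number of discs of radius $4s$. By merging, we cover them with discs $B(y_i,r_i)$, $r_i\asymp s$, whose doubles are disjoint. Choose $r'\in[1.2,1.8]$ such that $\partial B_{r'}$ misses all the doubles.

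Outside the discs $B(y_i,r_i)$, the mass in $B_{r'}$ is $O(c')$. For each of these discs inside $B_{r'}$, Lemma 4.1 at a suitable radius in $[r_i,2r_i]$ shows that its mass is within $C(c'+s\sqrt\Theta)$ of $8\pi\mathbb Z$. So $m(0,r')$ is within $\eta/4$ of $8\pi\mathbb Z$, a contradiction.

Let $s'=cs/\sqrt J$. By transport, Lemma 2.2 applies at scale $s'$ around $B(y,s)\times\{t'\}$. Some $y'\in B(y,s)$ has $u(y',t')\ge c'/\pi$. By the Harnack inequality, $u\ge c$ on $B(y',cs')$ during a later time interval of length $cs'^2$.

Now apply Lemma 5.2, with $c\sigma$ in place of $\sigma$, in frames centred at $y'$ whose radii double at each step. The $L^1$ bound for $\beta$ supplies the hypothesis for the next step, with $\mu$ multiplied by $e^{-C(J/\sigma)^2}$. After $O(K+\log(J/\sigma))$ steps, the radius in the original units lies in $[2r,4r)$, and at most $\sigma r^2/2$ of time has been used.

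Thus, in the frame with centre $x_0$ and radius $r$, there is $\mu$ with $\log(1/\mu)\lesssim(J/\sigma)^CK$ such that $\int\Theta^*dt\lesssim(J/\sigma)^2$ over the remaining interval. By the weak maximal inequality in time, Proposition 5.1 applies outside a set of the stated measure. ∎

### 5.3. Bounds for the dissipation

**Proposition 5.5.** *The function $J(t)=1+\int_0^t\int_\Omega\mathfrak d$ satisfies $J(t)\lesssim1+\log\frac T{T-t}$.*

*Proof.* The free energy $F=\int_\Omega(u\log u-uv+\frac12|\nabla v|^2)$ satisfies $F(t)+cJ(t)\le C$. By (3.1) and (2.1), $u$ and $\nabla v$ are bounded near $\partial\Omega$. A partition of unity therefore gives $F\ge\sum_iE_{\varphi_i}-C$, for finitely many fixed frames.

Inequality (5.8) also holds on $\Omega$, with $\zeta\equiv1$ and $\mu=1$. Hence $\int_0^t\|\beta\|_{H^1(\Omega)}^2\lesssim J(t)^2$.

Let $t<t'<T$. By the maximal inequality, Proposition 5.1 applies in all the fixed frames at some time in $[t,t']$, with $P\lesssim(J(t')/(t'-t))^2+1$. Lemma 4.4 at that time gives
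$$J(t)\le C\log\frac{CJ(t')}{t'-t}\le\frac12J(t')+C\log\frac C{t'-t}.$$
Iterate this along the times $t+(1-2^{-k})(T-t)/2$. ∎

**Proposition 5.6.** *Let $(x_0,t_0,\rho)$ be a seed with $t_0\ge T/2$ and $x_0$ in a fixed compact subset of $\Omega$. Let $r\ge\rho$ be small, $0<\sigma\le1$, $t_0\le t_+\le t_0+r^2$ and $t_++\sigma r^2<T$. Then the dissipation in $B(x_0,r)\times[t_0-r^2,t_+]$ is at most $C(K/\sigma)^\theta$.*

*Proof.* Enlarge the time interval by $\sigma r^2/2$ at both ends. By Proposition 5.5, the dissipation over all of $\Omega$ in the enlarged interval is at most $J_0=C\log\frac1{\sigma r^2}$. If $\sigma<r$, we are done. Otherwise $rJ_0^2$ is small, so all the discs below lie in $\Omega$.

Let $I$ be an interval between the original and the enlarged one, and let $I'$ be $I$ shortened by $\sigma r^2/J$ at each end. Suppose that $I'$ still contains the original interval. We claim that for large $J\le J_0$,
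$$\text{dissipation}\le J\text{ in }B(x_0,40rJ^2)\times I\ \Longrightarrow\ \text{dissipation}\le C(JK/\sigma)^\theta\text{ in }B(x_0,40rJ)\times I'.\tag{5.9}$$

Work in the frame of radius $rJ^2$. There $|I|\lesssim J^{-4}$, so $\int_I\sqrt\Theta\lesssim J^{-3/2}$. Some annulus of fixed width in $B_{1/2}\setminus B_{1/4}$ has mass at most $\eta_0/2$ at time $t_0$. By transport, a thinner annulus has mass at most $\eta_0$ throughout $I$. Choose $\varphi$ equal to $1$ on $B_{1/4}$, with $\nabla\varphi$ supported in the middle of that annulus.

Apply Lemma 2.2 at the scale $\delta=c(\sigma J^{-5})^{1/2}$. After the first half of the left margin of $I$, it gives $\delta^2u+\delta|\nabla v|\lesssim1$ on $\operatorname{supp}\nabla\varphi$. Interpolation with the mass and with (2.2) then gives $\Gamma\lesssim\delta^{-\theta}$.

In the second half of the left margin there is a time with $\Theta\lesssim(J/\sigma)^C$. At that time $E_\varphi\lesssim(J/\sigma)^\theta$ by Lemma 4.4. By Lemma 5.4, with $c\sigma J^{-5}$ in place of $\sigma$, and Lemma 4.4, there is a time in the right margin with $E_\varphi\ge-C\log(JK/\sigma)$. Now (2.5) proves (5.9).

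The bound in (5.9) is at most $\sqrt J$ as long as $J\ge C(K/\sigma)^{4\theta}$. Iterate with $J_0,J_0^{1/2},J_0^{1/4},\dots$ until this fails. The margins removed at each end add up to less than $\sigma r^2/2$. ∎

## 6. Classification of blow-up limits: proof of Theorem 3.2

### 6.1. The limit at the blow-up time

Proposition 5.5 gives $\int_0^T(\int_\Omega\mathfrak d)^{1/2}dt<\infty$. By transport, $u(t)$ converges weakly to a measure $u_T$ as $t\uparrow T$. By Lemma 2.2 and (3.1), a point $z$ with $u_T(\{z\})<\eta_0$ is not in $S$. Hence $S$ is finite. By the Hölder estimate, $u(t)$ converges locally uniformly on $\overline\Omega\setminus S$. Thus
$$u_T=u_*+\sum_{z\in S}m_z\delta_z,\qquad m_z\ge\eta_0,\qquad u_*\in L^1(\Omega)\cap C(\overline\Omega\setminus S).$$

Suppose that the limit $\nu$ in Theorem 3.2 is not of type (i). Then $\nu\neq0$, so along a subsequence $x_n$ converges to a point of $S$. Either $\nu$ has an atom with weight outside $8\pi\mathbb N$, or its non-atomic part is non-zero. In both cases there is a small disc such that the $\nu$-masses of the disc and of its closed double lie in the same component of $\mathbb R\setminus8\pi\mathbb Z$.

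After a fixed translation and dilation, we may therefore assume that $(x_n,t_n,\rho_n)$ are seeds with a common $\eta$. We use the frames with centres $x_n$ and radii $\rho_n$, and pass to subsequences freely.

### 6.2. The case $T-t_n=O(\rho_n^2)$

Put the origin of time at $T$. Then $t_n$ becomes $s_n\to s_*\le0$. Apply Proposition 5.6 with $r=\Lambda\rho_n$ and sum over dyadic time intervals. For each large $\Lambda$ and large $n$, we get
$$\int_s^0\Big(\int_{B_\Lambda}\mathfrak d\Big)^{1/2}dt\lesssim\Lambda^{1/4}|s|^{1/4}\qquad(s_n\le s<0).\tag{6.1}$$
The dissipation is also locally bounded for negative times. By transport, the densities converge to a vaguely continuous family of measures $\nu_s$, $s_*\le s\le0$, with $\nu_{s_*}=\nu$.

The measure $\nu_0$ is the limit of the rescalings of $u_T$. So it is zero or equal to $m_z\delta_y$, where $y=\lim(z-x_n)/\rho_n$. If $s_*=0$, we conclude that
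$$\nu=m_z\delta_y.\tag{6.2}$$

Now let $s_*<0$. The set $\mathcal R=\{(y,s):s_*<s\le0,\ \nu_s(\{y\})<\eta_0\}$ is relatively open. By transport and Lemma 2.2, the densities converge locally uniformly on $\mathcal R$. The Harnack inequality holds for them locally in $\mathcal R$, with constants independent of $n$.

Suppose that the limit density is positive at a point $(y_0,s_0)\in\mathcal R$ with $s_0<0$. By (6.1), every sufficiently distant point $y_1$ has $(y_1,s)\in\mathcal R$ for all $s$. Join $y_0$ to $y_1$ in a short time along a path that avoids the finitely many atoms of $\nu_{s_0}$ of weight at least $\eta_0$. Then stay at $y_1$ until time $0$. A Harnack chain along this path shows that $\nu_0$ has positive density at $y_1$, which is false.

Hence each $\nu_s$ with $s_*<s<0$ is a finite sum of atoms. By Fatou's lemma, for almost every $s$ and every $\Lambda\in\mathbb N$, the quantity $\int_{B_\Lambda}\mathfrak d(s)$ is bounded along a subsequence. Average Lemma 4.1 over the radii in $[\delta,2\delta]$ around an atom, and let $n\to\infty$ and then $\delta\to0$. This shows that the weight of the atom lies in $8\pi\mathbb N$.

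Measures of type (i) with bounded mass form a vaguely closed set. Letting $s\downarrow s_*$, we find that $\nu$ is of type (i), contrary to our assumption. So in this case only (6.2) can occur.

### 6.3. The case $\rho_n^2=o(T-t_n)$

Put the origin of time at $t_n$, and let $M_0=\nu(\mathbb R^2)>0$.

*Step 1: a scale with little dissipation.* Let $N=N_n\to\infty$ so slowly that the following hold. First, $m(0,2^{N/4};0)$ and $m(0,4^N;0)$ both tend to $M_0$. Second, Proposition 5.6 applies at the scale $4^N$, so that the dissipation in $B_{4^N}\times[-4^N,4^N]$ is $O(N^\theta)$.

Let $J_i$ be the part of this dissipation with $4^{i-1}\le|t|\le4^i$, and let $J_0$ be the part with $|t|\le1$. Put $\delta_i=\sum_{l\le i}2^{l-i}\sqrt{J_l}$. Then $\sum_{i\le N}\delta_i^2\lesssim N^\theta$. So there is $i\in[N/2,N]$ with
$$\delta_i\le\delta:=N^{-2/5}.$$
Set $r=2^i$. Then $\int_{-r^2}^{r^2}(\int_{B_{4^N}}\mathfrak d)^{1/2}dt\lesssim\delta r$. By transport, for $|t|\le r^2$ and $\Lambda\ge1$,
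$$m(0,\Lambda\delta r;t)\ge M_0-C/\Lambda-o(1),\qquad m(0,4^N/2;t)\le M_0+o(1).\tag{6.3}$$

Choose times $t_\pm\in\pm[r^2/4,r^2/2]$ with $r^2\int_{B_{4^N}}\mathfrak d\lesssim\delta^2$. At these times the frame of radius $r'=cr/\delta$ is calm. By Lemma 5.4, with $\sigma=\frac1{10}$, $J=CN^\theta$ and $K\lesssim N$, we can also arrange that $a\ge re^{-P}$ on $B_{2r}$ at time $t_+$, where $P\lesssim N^{1+C\theta}$.

*Step 2: the mass is $8\pi$.* Apply Lemma 4.3 at time $t_+$ in the frame of radius $r'$, with $L=N^{6/5}$. For each $\eta'>0$ it gives $m(0,crN^{-1/5};t_+)\le8\pi+\eta'$. Since $N^{-1/5}\gg\delta$, (6.3) yields $M_0\le8\pi$.

Lemma 4.1 at a suitable radius in $[r,2r]$, together with (6.3), gives $M_0\in8\pi\mathbb Z$. Hence $M_0=8\pi$.

*Step 3: the dissipation vanishes.* Lemma 4.5 now applies at $t_\pm$ in the frame of radius $r'$. Pass to the frame of radius $r$, and fix $\varphi$ equal to $1$ on $B_{1/2}$. In this frame $\varepsilon+|\xi|\to0$. On $B_4$ the errors $O(b^\kappa)$ in (4.4) are $o(1)$, and the $L^q$-averages of $f$ are $O(\delta)$.

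Consequently $W\to-4\log|x|$ in $W^{1,q}(B_4)$ for $q<2$. Since $\Delta Z\to0$ in $L^2(B_4)$, $Z$ tends in $H^2(B_2)$ to the mean of $4\log|x|$ over $B_1$. It follows that $W=-2\log b+o(1)$ uniformly on $B_1$. So the last three terms in (2.6) have the same limits at $t_-$ and $t_+$, and the first term is $\int\varphi u\log(ub)+o(1)$.

The part of this integral over $B(\xi,\Lambda\varepsilon)$ tends to $\int_{B_\Lambda}U_{1,0}\log\big((1+|x|^2)U_{1,0}\big)$. Since $|t\log t|\lesssim\sqrt t+t^2$, a dyadic annulus of radius $s\ge\Lambda\varepsilon$ contributes $O(\varepsilon/s+\delta s)$. The sum of these contributions is $O(1/\Lambda)+o(1)$. Therefore
$$E_\varphi(t_-)-E_\varphi(t_+)\to0 .$$

By (6.3) and Lemma 2.2, $\Gamma$ is bounded on $[t_-,t_+]$, and by Step 1 the integral on the right of (2.5) tends to zero. Hence the dissipation in $B_{1/2}\times[t_-,t_+]$ tends to zero.

*Step 4: the limit is a bubble.* Return to the frame of radius $\rho_n$. Since $r\to\infty$, the dissipation tends to zero on every bounded set. Choose $t'\in[0,1]$ with $\int_{B_{r/2}}\mathfrak d(t')\to0$. By transport, $u(t')$ also converges to $\nu$.

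Apply Lemma 4.5 at time $t'$ in calm frames whose radii tend to infinity slowly. It gives $u(t')-U_{\varepsilon_n,\xi_n}\to0$ in $L^1_{\rm loc}$, with $\varepsilon_n$ and $\xi_n$ bounded. As $\nu$ is not of type (i), $\varepsilon_n$ does not tend to zero. So $\nu$ is a bubble.

Since $\nu$ has no atoms, transport, Lemma 2.2 and the Hölder estimate show that the convergence at time $0$ is locally uniform. This is alternative (ii).

### 6.4. The collapse masses

It remains to show that $m_z\in8\pi\mathbb N$, since (6.2) is then of type (i).

Otherwise, choose $m'\in(0,m_z)$ such that $[m',m_z]$ contains no multiple of $8\pi$. Take $t_n\uparrow T$, and define $\rho_n$ by $m(z,\rho_n;t_n)=m'$. Then $\rho_n\to0$. Any limit $\nu$ with $x_n=z$ has total mass in $[m',m_z]$, so it is neither of type (i) nor a bubble. Nor can it be of the form (6.2), because then $y=0$, whereas $\nu(B_1)\le m'$. This contradiction proves Theorem 3.2. ∎

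## 7. Decomposition into bubbles: proof of Theorem 3.1

Write $m_z=8\pi k_z$, and let $t_n\uparrow T$ be arbitrary. We prove the following claim by induction on $k\ge1$.

*Claim.* Let $\Lambda_n\to\infty$ and $\Lambda_n\rho_n\to0$. Suppose that $m(y_n,\rho_n;t_n)$ and $m(y_n,\Lambda_n\rho_n;t_n)$ both tend to $8\pi k$. Then, along a subsequence, there are $k$ pairs $(\varepsilon_{i,n},\xi_{i,n})$ with the following properties:

- $\varepsilon_{i,n}+|\xi_{i,n}-y_n|\lesssim\rho_n$ and $\varepsilon_{i,n}^2=o(T-t_n)$;
- $|\xi_{i,n}-\xi_{l,n}|/(\varepsilon_{i,n}+\varepsilon_{l,n})\to\infty$ for $i\ne l$;
- $\varepsilon_{i,n}^2u(\xi_{i,n}+\varepsilon_{i,n}\,\cdot\,,t_n)\to U_{1,0}$ locally uniformly.

Take a smallest disc inside $B(y_n,\Lambda_n\rho_n)$ that has mass $8\pi k-2\pi$. Its radius is at most $\rho_n$, and it meets $B(y_n,\rho_n)$. Rescale it to the unit disc, and let $\nu$ be a vague limit. The total mass of $\nu$ lies in $[8\pi k-2\pi,8\pi k]$, so by Theorem 3.2 it equals $8\pi k$. By minimality, $\nu$ is not a single atom.

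If $\nu$ is a bubble, then $k=1$ and the claim holds. Otherwise $\nu$ has at least two atoms, with weights $8\pi k_i$ that add up to $8\pi k$. In the rescaled variables, discs around these atoms with radii tending to zero slowly satisfy the hypothesis of the claim with $k_i<k$. The bubbles found at different atoms are separated as required. This proves the claim.

Apply the claim at each $z\in S$, with $y_n=z$ and $\rho_n\to0$ slowly. For fixed $\Lambda$, the discs $B(\xi_{i,n},\Lambda\varepsilon_{i,n})$ are eventually disjoint. On each of them, $u(t_n)$ minus the corresponding bubble tends to zero in $L^1$. Together they carry mass $m_z-O(\Lambda^{-2})-o(1)$. So the rest of $B(z,\delta)$ has mass at most
$$\int_{B(z,\delta)}u_*+O(\Lambda^{-2})+o(1).$$
Outside the discs $B(z,\delta)$, $u(t_n)\to u_*$ uniformly. Letting $n\to\infty$, then $\Lambda\to\infty$ and $\delta\to0$, we obtain the $L^1$ convergence of Theorem 3.1 along a subsequence.

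Finally, let $d(t)$ be the infimum, over all choices of parameters, of
$$\Big\|u(t)-u_*-\sum_{z,i}U_{\varepsilon_{z,i},\xi_{z,i}}\Big\|_{L^1(\Omega)}+\sum_{z,i}\Big(|\xi_{z,i}-z|+\frac{\varepsilon_{z,i}}{\sqrt{T-t}}\Big)+\sum_z\sum_{i\ne l}\frac{\varepsilon_{z,i}+\varepsilon_{z,l}}{|\xi_{z,i}-\xi_{z,l}|}.$$
Every sequence $t_n\uparrow T$ has a subsequence along which $d\to0$. Hence $d(t)\to0$ as $t\uparrow T$. Choosing almost minimising parameters at each time proves Theorem 3.1. ∎
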